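\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newenvironment{pf}{{\it Proof:}\quad}{\hfill$\square$\vskip 12pt}

\begin{document}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\F{\mathcal F}
\def\A{\mathcal A}
\def\C{\mathcal C}
\def\N{\mathcal N}
\def\til{\widetilde}

\title{Branching, the Gromov norm and limit sets of leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the foliated Gromov norm of a taut foliation of a closed
hyperbolic $3$--manifold exceeds the ordinary Gromov norm exactly when the
leaf space branches in both directions. This removes the hypothesis of
asymptotic separation from a theorem of Calegari. The strict inequality is a
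case of a result on tree--like actions, valid in every dimension $n\ge 3$.

A second argument, which builds on Calegari's transverse laminations, shows
that two--sided branching in fact implies asymptotic separation. More
generally, a leaf has the whole sphere as its limit set only if the foliation
is $\R$--covered, as Fenley conjectured.

Finally, we construct foliations with two--sided branching arbitrarily close
to a fibration. So the gap between the two norms has no positive lower bound,
even on a fixed manifold.
\end{abstract}

\maketitle

\section{Introduction}

By work of W. Thurston and F. Bonahon \cite{Bo}, a two--sided incompressible
surface in a closed hyperbolic $3$--manifold $M$ is either a virtual fiber or
quasi--Fuchsian. The dual tree tells the two cases apart, being a line in the
first and branched in the second. For a taut foliation $\F$ the dual tree is
replaced by the leaf space of $\til\F$. This $1$--manifold may be a line, in
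which case $\F$ is {\em $\R$--covered}, or it may branch in one direction or in
both. One would like to know how the branching shows up in the geometry of $M$.

D. Calegari \cite{C00} approached this question through the {\em foliated
Gromov norm} $\|([M],\F)\|_{FG}$, the infimum of the $L_1$ norms of fundamental
cycles whose simplices are transverse to $\F$. He proved that it equals the
Gromov norm $\|[M]\|_G$ if $\F$ branches in at most one direction. He also
proved that it is strictly larger if $\F$ is {\em asymptotically separated},
meaning that some leaf of $\til\F$ has a hyperbolic half--space on each side.
T. Kuessner \cite{K03} extended the second result to most cusped manifolds.
Whether two--sided branching suffices for strict inequality was left to depend
on a conjecture of S. Fenley about limit sets; see \cite[\S 2.5]{C00}. We prove
that it does suffice.

\vskip 12pt
{\noindent\bf Corollary \ref{dichotomy}.}
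{\it Let $\F$ be a taut foliation of a closed oriented hyperbolic $3$--manifold
$M$. Then
$$\|[M]\|_G<\|([M],\F)\|_{FG}$$
if and only if $\F$ has two--sided branching.}
\vskip 12pt

The strict inequality comes from theorem~\ref{aligned}, which concerns
arbitrary non--elementary actions on tree--like objects. It holds for every
finite volume hyperbolic manifold of dimension $n\ge3$ which is not
commensurable with the figure--eight knot complement. We make no claim about
that commensurability class. The proof does not involve limit sets. By a
separate argument we then prove Fenley's conjecture itself.

\vskip 12pt
{\noindent\bf Theorem \ref{limitsets}.}
{\it Let $\F$ be a taut foliation of a closed hyperbolic $3$--manifold. If $\F$
is not $\R$--covered, then no leaf of $\til\F$ has limit set $S^2_\infty$.
Moreover, $\F$ is asymptotically separated if and only if it has two--sided
branching.}
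\vskip 12pt

For two--sided branching, Fenley \cite{F98} showed that the limit sets are
either all equal to $S^2_\infty$ or all of Hausdorff dimension less than $2$.
Much more is known when $\F$ is almost transverse to a quasigeodesic
pseudo--Anosov flow (see \cite{FLT} and the references there) or is an Anosov
foliation \cite{F22}, but such flows are not known to exist in general. The new
step here is theorem~\ref{polygon}, which says that an essential lamination with
an ideal polygon bundle in its complement, and no compact leaf, is
asymptotically separated. We combine it with the laminations constructed in
\cite{C06}, and with \cite{F22} in the Anosov case.

It is natural to ask next whether the two norms differ by a definite amount.
They do not.

\vskip 12pt
{\noindent\bf Theorem \ref{nogap}.}
{\it There is a closed hyperbolic $3$--manifold $M$ with a smooth family of taut
foliations $\F_\epsilon$ such that $\F_0$ is a fibration and $\F_\epsilon$ has
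two--sided branching for $\epsilon\ne0$. The differences
$\|([M],\F_\epsilon)\|_{FG}-\|[M]\|_G$ are positive for $\epsilon\neq 0$, and
tend to $0$ with $\epsilon$.}
\vskip 12pt

Several ideas are borrowed. Like \cite{C00} and \cite{K03}, section 2 starts
from D. Jungreis' description of efficient cycles \cite{J}. Its use of centers
of tripods comes from the theory of boundary maps to trees and dendrites
\cite{AS,DM}. The count in section 3 is an inequality of Milnor--Wood type. It
is modelled on the bound of D. Gaboriau and G. Levitt for the number of orbits
of branch points in an $\R$--tree \cite{GL}, and the rays which hold a surface in
place there were suggested by shrinkwrapping \cite{CG}. Section 4 amalgamates
two deformations of the kind used by G. Meigniez \cite{Me} to produce one--sided
branching.

\section{Branching and the foliated norm}

\subsection{Sides of leaves}

Throughout, $M$ is a compact connected oriented $n$--manifold and
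$\Gamma=\pi_1(M)$. Foliations have codimension one and are transverse to
$\partial M$. Fundamental cycles are taken relative to $\partial M$.

\begin{defn}
A foliation is {\em taut} if some closed transversal meets every leaf, and no
closed transversal is null--homotopic.
\end{defn}

For closed hyperbolic $3$--manifolds the second condition follows from the
first, by Novikov's theorem. Each leaf $\lambda$ of $\til\F$ is closed and
divides $\til M$ into two connected open sets, its {\em sides}. We co--orient
$\til\F$ and call the sides $\lambda^+$ and $\lambda^-$. Write $\lambda<\mu$ if
a positive transversal runs from $\lambda$ to $\mu$. Then
$\overline{\mu^+}\subset\lambda^+$ and $\overline{\lambda^-}\subset\mu^-$. Note
that a positive side, or its closure, contains with any leaf all greater
leaves, and symmetrically for negative sides.

We say $\F$ {\em branches in the positive direction} if two incomparable leaves
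have a common lower bound, and {\em in the negative direction} if two
incomparable leaves have a common upper bound. It has {\em two--sided branching}
if both occur, and is $\R$--covered if neither does.

A singular simplex is {\em transverse} if it pulls $\F$ back to a foliation
conjugate to an affine one. As in \cite{C00}, it is not allowed to fold along a
leaf (compare \cite{K}). Thus the vertices of a lift lie on pairwise comparable
leaves, and this is all that our lower bounds use.

\begin{lem}\label{sides}
Let $\F$ be taut.
\begin{enumerate}
\item Every side contains a translate of every leaf.
\item If $\F$ is not $\R$--covered, every side contains two disjoint sides.
\item If $\F$ has two--sided branching, then for any sides $A,B$ there is
$g\in\Gamma$ with $g\overline A\subset B$.
\end{enumerate}
\end{lem}
\begin{pf}
Tautness passes to the finite cover on which $\F$ is co--oriented. So for any
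leaves $\lambda,\mu$ there are $g,g'\in\Gamma$ preserving the co--orientation,
with $g\mu<\lambda<g'\mu$. This gives (1). It also gives the conclusion of (3)
whenever $A$ and $B$ have the same sign.

Suppose $\lambda_1,\lambda_2>\lambda$ are incomparable. The transversal from
$\lambda$ to either one misses the other, so each lies on the negative side of
the other. Hence $\lambda^+$ contains the disjoint sides $\lambda_1^+$ and
$\lambda_2^+$, and $\lambda_2^-$ contains $\lambda_1^+$. Branching in the negative
direction gives the same statements with the signs reversed. Now (2) and (3)
follow from the first paragraph.
\end{pf}

\subsection{Nested families}

We abstract the properties of sides that we need.

\begin{defn}
A {\em nested family} is a nonempty countable $\Gamma$--invariant collection $\N$
of nonempty subsets of $\til M$, closed under complements, such that for all
$A,B\in\N$ one of $A\cap B$, $A\cap B^c$, $A^c\cap B$, $A^c\cap B^c$ is empty.
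\end{defn}

Following M. Sageev \cite{S}, let $K\subset\{0,1\}^\N$ be the space of
subfamilies $\kappa$ which contain one set from each complementary pair, and
whose members intersect pairwise. It is compact and metrizable. Every pairwise
intersecting subfamily extends to a maximal one, and a maximal one is a point
of $K$. A point $v\in\til M$ has a {\em label}
$\kappa(v)=\{A\in\N:v\in A\}\in K$. We regard $A\in\N$ also as the closed and
open set $\{\kappa:A\in\kappa\}$ in $K$. Two members are disjoint in $K$ exactly
when they are disjoint in $\til M$. Say that $A$ {\em cuts} a set if both $A$ and
$A^c$ meet it.

\begin{defn}
Three points of $K$ form a {\em tripod} if they lie respectively in three
pairwise disjoint members of $\N$. A subset of $K$ is {\em aligned} if it
contains no tripod. A singular simplex in $M$ is {\em aligned} if the labels of
the vertices of a lift form an aligned set. The family $\N$ is {\em elementary}
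if $K$ has a nonempty $\Gamma$--invariant subset which is finite or aligned.
\end{defn}

The tripods form an open subset of $K^3$. The {\em center} of a tripod is the
point of $K$ consisting of the members which contain at least two of its three
points.

\begin{lem}\label{centers}
The center is a locally constant function of the tripod, and takes countably
many values.
\end{lem}
\begin{pf}
Let $B_1,B_2,B_3\in\N$ be disjoint and let $A\in\N$. One of $A,A^c$ contains two
of the $B_i$. This is clear if $A$ cuts none of them, and if $A$ cuts $B_1$, say,
then $B_1^c$ lies in $A$ or in $A^c$ by nestedness. So all tripods in
$B_1\times B_2\times B_3$ have the same center.
\end{pf}

\subsection{Rigidity of labels}

Let $n\ge3$ and suppose $\Gamma$ is a lattice in $G=\text{Isom}^+(\H^n)$. Fix
$\xi_0\in S^{n-1}_\infty$. Let $G_0$ be its stabilizer, and let
$T\cong\R^{n-1}$ be the normal subgroup of translations in $G_0$. We use Moore's
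theorem \cite{Z}: in a unitary representation of $G$, a vector fixed by a
noncompact closed subgroup is fixed by $G$. In particular $\Gamma$ is ergodic on
$S^{n-1}_\infty\times S^{n-1}_\infty$.

\begin{lem}\label{rigid}
Suppose $\N$ is not elementary. Let $m$ be a measurable map from $G$ to the
probability measures on $K$, and let $T_0$ be a lattice in $T$. Suppose that
$m(\gamma gt)=\gamma_*m(g)$ almost everywhere, for each $\gamma\in\Gamma$ and
$t\in T_0$. Then there is a measurable equivariant map
$\psi:S^{n-1}_\infty\to K$ such that $m(g)$ is the point mass at $\psi(g\xi_0)$
for almost every $g$.
\end{lem}
\begin{pf}
Choose a probability measure $\nu$ on $G_0$ in the class of Haar measure, and put
$$\overline m(g)=\int_{G_0}\int_{T/T_0}m(gpt)\,dt\,d\nu(p).$$
This map is $\Gamma$--equivariant, and it is right $T$--invariant because $T$ is
normal in $G_0$. For $p\in G_0$ the measures $\overline m(gp)$ and
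$\overline m(g)$ have the same null sets. So the support of $\overline m(g)$
depends only on $\xi=g\xi_0$; call it $I(\xi)$. It suffices to show that $I(\xi)$
is almost always a single point.

We first show that it is almost always aligned. For a center $z$, let $F_z(g)$
be the measure, for $\overline m(g)^3$, of the set of tripods with center $z$. Then
$F_{\gamma z}(\gamma g)=F_z(g)$ and $\sum_zF_z\le1$. If $\Gamma_z$ is the
stabilizer of $z$, it follows that
$$\int_{\Gamma_z\backslash G}F_z^2\le\int_{\Gamma_z\backslash G}F_z
=\int_{\Gamma\backslash G}\sum_{z'\in\Gamma z}F_{z'}<\infty.$$
Since $F_z$ is $T$--invariant, it is constant by Moore's theorem. The orbit of
$z$ is infinite, so $\Gamma_z\backslash G$ has infinite volume and $F_z=0$. By
lemma~\ref{centers} the open set of all tripods is null for almost every $g$.
Hence $I(\xi)$ is aligned.

Now suppose $I(\xi)$ has more than one point with positive probability. Then some
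$A\in\N$ cuts $I(\xi)$ with positive probability. Let $\A$ be the invariant family
of those $B\in\N$ which contain $I(\xi)$ with positive probability. Given
$B,B'\in\A$, ergodicity on pairs provides $\xi,\xi'$ and $\gamma\in\Gamma$ such
that $I(\xi)\subset B$, $I(\xi')\subset B'$, and $\gamma A$ cuts both $I(\xi)$ and
$I(\xi')$. If $B$ and $B'$ were disjoint, $\gamma A$ would cut both $B$ and $B^c$,
contrary to nestedness. So the members of $\A$ intersect pairwise, and the
invariant set $Y=\bigcap_{B\in\A}B\subset K$ is nonempty.

Since $\N$ is not elementary, $Y$ meets three disjoint members $B_1,B_2,B_3$. Then
no $B_i^c$ belongs to $\A$. So almost every $I(\xi)$ meets all three $B_i$, and is
not aligned. This is a contradiction.
\end{pf}

The lattice $T_0$ will be supplied by the following fact.

\begin{lem}\label{translations}
Let $d\ge2$, and let $R$ be the closure of the group generated by the reflections
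in the facets of a regular simplex in $\R^d$. Then $R$ contains a lattice of
translations.
\end{lem}
\begin{pf}
The linear part of $R$ is irreducible and $R$ fixes no point, so $R$ preserves no
proper affine subspace. We claim $R$ has a nontrivial abelian normal subgroup. If
$R$ is discrete this follows from Bieberbach's theorem. Otherwise its identity
component is not compact, since the fixed set would be an invariant subspace. It
is therefore not semisimple, and we take the last nontrivial term in the derived
series of its radical.

An abelian group of Euclidean isometries acts by translations on a unique maximal
nonempty affine subspace, which is preserved by its normalizer. So our subgroup
consists of translations of $\R^d$. These span $\R^d$, by irreducibility.
\end{pf}

\subsection{The norm detects two--sided branching}

In this subsection $n\ge 3$, and the interior of $M$ is a finite volume hyperbolic
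manifold not commensurable with the figure--eight knot complement. This includes
all closed hyperbolic manifolds of dimension at least $3$.

Let $X_j\subset(\overline{\H^n})^{j+1}$ be the space of ordered nondegenerate
geodesic $j$--simplices, possibly with ideal vertices. Fix a positively oriented
regular ideal simplex $\Delta=(\xi_0,\dots,\xi_n)$. The map $g\mapsto g\Delta$
identifies $\widehat G=\text{Isom}(\H^n)$ with the set of regular ideal simplices
in $X_n$. Let $\varepsilon=\pm1$ be the orientation of a simplex.

Let $z_k$ be fundamental cycles whose norms tend to $\|[M]\|_G$. If there are cusps,
regard $z_k$ as a relative cycle in the $2^{-k}$--thick part. Straightening $z_k$ and
alternating over the orderings of the vertices gives a chain $c_k$, whose
nondegenerate part is a signed measure on $\Gamma\backslash X_n$. The next theorem
is due to Jungreis \cite{J} for closed manifolds. The cusped case is due to Kuessner
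\cite{K03} and to R. Frigerio, E. Grammatica and B. Martelli \cite{FGM}.

\begin{thm}\label{efficient}
The measures $c_k$ converge weak--$*$ to $\varepsilon$ times the Haar measure on
$\Gamma\backslash\widehat G$, normalized to have total mass $\|[M]\|_G$.
\end{thm}

We take the same limit while keeping track of the labels of the vertices.

\begin{thm}\label{aligned}
Let $\N$ be a nested family in $\til M$ which is not elementary. Then there is
$\delta>0$ such that every fundamental cycle made of aligned simplices has norm at
least $\|[M]\|_G+\delta$.
\end{thm}
\begin{pf}
Suppose instead that the cycles $z_k$ above are aligned. Recording the label of each
vertex along with its position lifts $c_k$ to a signed measure $\mu_k$ on
$\Gamma\backslash(\overline{\H^n}\times K)^{n+1}$, of total variation at most the norm
of $z_k$.

No mass is lost in theorem~\ref{efficient}. So the mass of the degenerate simplices
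tends to $0$, and since $K$ is compact, the restrictions of the $\mu_k$ to
$\Gamma\backslash(X_n\times K^{n+1})$ form a tight sequence. After passing to a
subsequence they converge, against all bounded continuous functions, to a signed
measure $\mu$. The total variation of $\mu$ is at most $\|[M]\|_G=\int\varepsilon\,d\mu$.
Hence $\mu=\varepsilon|\mu|$, and $|\mu|$ projects to Haar measure on
$\Gamma\backslash\widehat G$. Being aligned is a closed condition, so the labels are
aligned $|\mu|$--almost everywhere.

Lift $|\mu|$ to $\widehat G\times K^{n+1}$, and let $m_i(g)$ be the conditional
distribution of the $i$th label given the simplex $g\Delta$. The maps $m_i$ are
$\Gamma$--equivariant. Since $\mu$ is alternating,
\begin{equation}\label{symmetry}
m_i(g)=m_0(gs_i),
\end{equation}
where $s_i\in G$ is a symmetry of $\Delta$ taking $\xi_0$ to $\xi_i$.

Let $\partial_j$ be the map which forgets the $j$th vertex and its label. On
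alternating chains $\partial=(-1)^j(n+1)\partial_j$. Let $\phi$ be a compactly supported
continuous function on $\Gamma\backslash(X_{n-1}\times K^n)$; the action here is proper
because $n\geq 3$. The boundary of $c_k$ is zero, or lies deep in the cusps. So
$\int\phi\circ\partial_j\,d\mu_k=0$ for large $k$, and therefore $(\partial_j)_*\mu=0$.

Let $r_j$ be the reflection in the $j$th facet of $\Delta$. The only regular ideal
simplices with the same $j$th facet as $g\Delta$ are $g\Delta$ and $gr_j\Delta$, and their
orientations are opposite. So $(\partial_j)_*\mu=0$ implies that almost everywhere
$$m_0(gr_j)=m_0(g)\qquad(j=1,\dots,n).$$
The elements of $\widehat G$ under which $m_0$ is right invariant form a closed
subgroup. On a horosphere at $\xi_0$, the elements $r_1,\dots,r_n$ are the reflections in
the facets of a regular Euclidean simplex. By lemma~\ref{translations}, $m_0$ is
invariant under a lattice in $T$.

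By lemma~\ref{rigid} and (\ref{symmetry}), for almost every $g\in G$ the $i$th vertex of
$g\Delta$ almost surely has label $\psi(g\xi_i)$. Thus
$\psi(g\xi_0),\psi(g\xi_1),\psi(g\xi_2)$ almost never form a tripod. As $G$ is transitive on
triples of distinct points of $S^{n-1}_\infty$, the map $\psi$ takes almost no triple to a
tripod. The support of the image of Lebesgue measure under $\psi$ is then a nonempty
invariant aligned subset of $K$, contrary to hypothesis.
\end{pf}

\begin{thm}\label{strict}
Let $M$ be as above, and let $\F$ be a taut foliation of $M$ with two--sided branching.
Then
$$\|[M]\|_G<\|([M],\F)\|_{FG}.$$
\end{thm}
\begin{pf}
Let $\N$ consist of the sides of the translates of one leaf, and their complements.
Distinct leaves are disjoint and connected, so $\N$ is nested. If
$\mu_1\le\mu_2\le\mu_3$, then a member of $\N$ containing $\mu_2$ contains $\mu_1$ or $\mu_3$.
So transverse simplices are aligned.

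By lemma~\ref{sides}(3), every member of $\N$ can be translated into every other. Hence
every orbit in $K$ meets every member. By lemma~\ref{sides}(2) and (3), there are
arbitrarily many pairwise disjoint members. So every orbit is infinite and contains a
tripod, and theorem~\ref{aligned} applies.
\end{pf}

For taut foliations of closed $3$--manifolds which are $\R$--covered or have one--sided
branching, the two norms are equal \cite[Theorems 2.2.10 and 2.5.9]{C00}. This gives the
following.

\begin{cor}\label{dichotomy}
Let $\F$ be a taut foliation of a closed oriented hyperbolic $3$--manifold $M$. Then
$\|[M]\|_G<\|([M],\F)\|_{FG}$ if and only if $\F$ has two--sided branching.
\end{cor}

\section{Limit sets of leaves}

In this section $M=\H^3/\Gamma$ is a closed oriented hyperbolic $3$--manifold. From the
previous section we need only lemma~\ref{sides}.

\subsection{Bushy families}

\begin{defn}
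A $\Gamma$--invariant family of nonempty subsets of $\H^3$ is {\em bushy} if
\begin{enumerate}
\item[(a)] every member contains two disjoint members, and
\item[(b)] for every compact $D\subset\H^3$ there are finitely many members
$B_1,\dots,B_r$ such that each member meeting $D$ contains some $B_i$.
\end{enumerate}
\end{defn}

\begin{lem}\label{pingpong}
Let $H$ be a subgroup of $\Gamma$, let $D$ be compact, and suppose every member of a
bushy family meets $HD$. Then every member $A$ contains a member $B$ such that $h_1B$ and
$h_2B$ are disjoint subsets of $B$, for some $h_1,h_2\in H$. In particular $H$ is not
abelian.
\end{lem}
\begin{pf}
For a member $A'$, let $I(A')$ be the set of $i$ such that $A'$ contains an
$H$--translate of $B_i$. This set is nonempty. Choose $A'\subset A$ with $I(A')$ minimal,
and a translate $B=hB_i\subset A'$. By minimality, every member inside $B$ contains an
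$H$--translate of $B$. Apply this to two disjoint members inside $B$. Finally $h_1h_2B$ and
$h_2h_1B$ are disjoint, so $h_1$ and $h_2$ do not commute.
\end{pf}

\begin{lem}\label{sidesbushy}
If $\F$ is taut and not $\R$--covered, the sides of the leaves of $\til\F$ form a bushy
family.
\end{lem}
\begin{pf}
Condition (a) is lemma~\ref{sides}(2). For (b), cover $D$ by finitely many foliation
charts, each lying between two plaques of a larger chart. A side which meets such a chart
contains the leaf $\mu$ through one of these two plaques. Its complement is connected and
misses $\mu$, so it contains a side of $\mu$.
\end{pf}

\subsection{Polygon regions}

Let $\Lambda$ be an essential lamination of $M$ with no compact leaf. Suppose some
complementary region is a bundle over $S^1$ whose fiber is an ideal $q$--gon $P$, with
$q\ge3$.

By \cite{GO}, the leaves of $\til\Lambda$ are properly embedded planes, and every point has
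arbitrarily small open product charts $\R^2\times\R$ which meet each leaf in at most one
plaque. We call such charts {\em boxes}. Let $W$ be the closure of a lift of our region. Then
$W\cong P\times\R$ is bounded by $q$ leaves, and it meets each box in a set $\R^2\times J$,
where $J$ is an interval or is empty.

Let $P_0\subset P$ be a compact $2q$--gon obtained by cutting off the ends of $P$. We call
$P_0\times\R$ the {\em core} of $W$, and take it to be invariant under the stabilizer of $W$.
This stabilizer is infinite cyclic and acts cocompactly on the core, so the core stays a
bounded distance from a geodesic, the {\em axis} of $W$. The rest of $W$ consists of $q$
{\em spikes}, each of which meets exactly two boundary leaves. The $q$ components of
$\H^3-W$, and their translates, are called {\em wings}.

If a leaf has translates of $W$ on both sides, replace it and its translates by pairs of
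nearby parallel leaves. This moves the wings a bounded distance and does not affect limit
sets. So in this subsection and the next we assume that distinct translates of $W$ are
disjoint.

\begin{lem}\label{wings}
For any wings $A,A'$ there is $g\in\Gamma$ with $gA^c\subset A'$. Moreover, the wings form a
bushy family.
\end{lem}
\begin{pf}
Let $A_1,\dots,A_q$ be the wings of $W$ in cyclic order. Choose points $x_k$ in the spike
between $A_i$ and $A_{i+1}$ whose distance from the core tends to infinity. After passing to a
subsequence, there are $g_k\in\Gamma$ such that the points $g_kx_k$ lie in one small box, the
$g_kW$ are distinct, and their cores miss the box. Then $g_kW$ meets the box in
$\R^2\times J_k$, where the intervals $J_k$ are disjoint. All but two of them are compact, and
for these the two boundary plaques lie in $g_k\partial A_i$ and $g_k\partial A_{i+1}$.

Choose $k\neq l$ for which the two plaques occur in the same order. After exchanging $k$ and
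$l$ if necessary, $g_lW\subset g_kA_{i+1}$ and $g_kW\subset g_lA_i$. The connected set $g_lA_i^c$
contains $g_lW$ and misses $g_kW$, so $g_lA_i^c\subset g_kA_{i+1}$. Since $q\ge3$ we have
$A_{i+2}\subset A_i^c$. Thus $A_{i+1}$ contains translates of both $A_i^c$ and $A_{i+2}$, for every
$i$. The first claim follows by going around the polygon, and it implies (a).

A wing which contains $gW$ contains a wing of $gW$. So for (b) it suffices to find finitely
many translates of $W$ such that each wing meeting $D$ contains one of them. We may take $D$ to
be a ball meeting $W$. Then a wing containing $D$ contains $W$, and we need only consider wings
whose boundary meets $D$.

If no finite set of translates will do, there are such wings $B_k$ with the property that each
translate of $W$ lies in only finitely many of them. Every wing contains a translate of $W$, so
we may take the $B_k$ to be distinct. After passing to a subsequence, their boundaries meet one
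box in plaques which converge monotonically to a plaque of a leaf $\Pi$, and the $B_k$ are
nested. They cannot increase, because $B_1$ contains a translate of $W$. So they decrease, and
they all contain one side $\Pi^+$ of $\Pi$. Hence $\Pi^+$ contains no translate of $W$.

It follows that $\Pi^+$ contains no translate $g\Pi$. For otherwise infinitely many of the planes
$g\partial B_k$ would lie in $\Pi^+$, and so would all but at most one of the translates of $W$
which they bound. Consequently no box meets three translates of $\Pi$, since the middle one would
have a translate on each side. So $\Pi$ covers a compact leaf, contrary to assumption.
\end{pf}

\subsection{Counting polygons with a quasi--Fuchsian surface}

\begin{thm}\label{polygon}
Let $\Lambda$ and $W$ be as above. Then each boundary leaf of $W$ has a hyperbolic half--space on
each side.
\end{thm}
\begin{pf}
By the theorem of J. Kahn and V. Markovic \cite{KM}, $\Gamma$ contains a quasi--Fuchsian group
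$H\cong\pi_1(\Sigma)$, where $\Sigma$ is a closed orientable surface. Let $\C$ be the convex hull of
its limit set, and let $\Omega$ be one of the two components of its domain of discontinuity. We
will show that some wing $A$ misses $\C$. Then $A$ lies on one side of $\C$, so $A^c$ contains a
half--space. By lemma~\ref{wings} every wing contains a half--space, and the theorem follows.

Suppose then that every wing meets $\C$. Fix an integer $k>4|\chi(\Sigma)|$. We will construct a
bounded cocycle whose value on $[\Sigma]$ is too large.

\vskip 6pt
{\noindent\it Step 1: regions and rays.}
Choose an open disk in $\Omega$ disjoint from its other $H$--translates, and $k$ disjoint subdisks.
Let $W_j$ be a translate of $W$ whose axis has both endpoints in the $j$th subdisk. The regions
$hW_j$, for $h\in H$ and $1\le j\le k$, have distinct axes, so they are pairwise disjoint. Identify
$W_j$ with $P\times\R$, and put $\tau_j=P_0\times\{0\}$.

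Let $A$ be a wing of $W_j$. Since $H$ is cocompact on $\C$, lemmas~\ref{pingpong} and \ref{wings}
give a wing $B\subset A$ and a nontrivial $h\in H$ with $hB\subset B$. Join a point $b\in B$ to $hb$ by
a path in $B$. The images of this path under $1,h,h^2,\dots$ form a proper ray in $B$ which stays a
bounded distance from $\C$. Extend the ray backwards through $A$, so that it starts on
$\tau_j\cap\partial A$.

Do this for all $kq$ wings. Let $N$ be a closed metric neighborhood of $\C$ which contains all these
rays and all the $\tau_j$. Let $E$ be the component of $\H^3-N$ facing $\Omega$. Then $E$ is simply
connected and $E/H\cong\Sigma\times\R$.

\vskip 6pt
{\noindent\it Step 2: maps to the hyperbolic plane.}
Let $P^*$ be a regular ideal $q$--gon in $\H^2$. Let $S$ be its double, a hyperbolic sphere with $q$
cusps, and let $\overline S$ be $S$ with the cusps filled in. Choose a continuous map $p$ from $P$ to
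the compactification of $P^*$ with the following properties. It collapses the $q$ sides of $P$, and
nothing else, to the $q$ vertices of $P^*$. It takes each component of $P-P_0$ into a closed side of
$P^*$. It takes the interior of $P_0$ homeomorphically onto the interior of $P^*$. Define a continuous
map
$$f:W_j-\tau_j\to\overline S$$
by sending $(x,t)$ to the point $p(x)$ in the upper copy of $P^*$ if $t\ge0$, and in the lower copy if
$t\le0$. The points sent to cusps are exactly those of $\partial W_j$.

Let $C$ be a component of $E\cap W_j$. Since $E$ is simply connected, every component of $\partial C$
separates $E$. So each component of $E-C$ is adjacent to just one component of $\partial C$. By van
Kampen's theorem, $\pi_1(C)$ is normally generated by loops in $\partial C$.

Such a loop lies in an annulus $\partial A-\tau_j$, where $A$ is a wing of $W_j$. Join the ray in $A$
across $\tau_j$ to the ray in another wing of $W_j$. This gives a proper line in $N$ which crosses the
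plane $\partial A$ once, at a point of $\tau_j$. The winding number of our loop in the annulus is its
linking number with this line. That number is zero, because the loop bounds a singular disk in $E$.
Hence $\pi_1(C)\to\pi_1(W_j-\tau_j)$ is trivial.

The restriction of $f$ to the interior of $C$ therefore lifts to the universal cover $\H^2$ of $S$.
Near a point of $\partial C$ the lift takes values in a single small horoball. So it extends
continuously to $C$, sending each component of $\partial C$ to one ideal point. Extend it further to a
continuous map
$$f_C:E\to\overline{\H^2}$$
which is constant on each component of $E-C$. For $h\in H$ put $f_{hC}=f_C\circ h^{-1}$. We call all
the sets $hC$ {\em pieces}. They are connected and pairwise disjoint.

\vskip 6pt
{\noindent\it Step 3: a bounded cocycle.}
For a piece $C$ and $x,y,z\in E$, let $a_C(x,y,z)$ be the signed area of the geodesic triangle with
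vertices $f_C(x),f_C(y),f_C(z)$. The orientation of $S$ is chosen for each $j$ in step 4. Each $a_C$ is a
cocycle, and $|a_C|\le\pi$.

Fix $x,y,z$. At most three pieces contain one of these points. If $C$ is another piece and
$a_C(x,y,z)\ne0$, then the points lie in three different components of $E-C$. At most one piece has this
property. For a second piece $C'$ lies in one component of $E-C$, and the union of $C$ with the remaining
components is a connected set which misses $C'$ and contains two of the points.

Thus $a=\sum_Ca_C$ is an $H$--invariant cocycle with $|a|\le4\pi$. Evaluating it on the vertices of lifted
simplices gives a singular cocycle on $E/H$, and
\begin{equation}\label{upper}
|\langle a,[\Sigma]\rangle|\le4\pi\|[\Sigma]\|_G=8\pi|\chi(\Sigma)|.
\end{equation}

\vskip 6pt
{\noindent\it Step 4: its value.}
Realize $\Sigma$ as a level surface in $E/H$. Triangulate it so finely that each triangle of $\til\Sigma$
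lies in a box of diameter less than $1$ contained in $E$. Since $H$ permutes the regions $hW_j$ freely,
$$\langle a,[\Sigma]\rangle=\sum_{j=1}^k\ \sum_{C\subset W_j}a_C(\til\Sigma).$$

Fix $j$ and a piece $C\subset W_j$. The lifts of the two copies of $P^*$ tile $\H^2$. If a box $U\subset E$
misses the core of $W_j$, then $f_C(U)$ lies in one closed edge of the tiling. Indeed, either $U$ misses $C$
and $f_C(U)$ is a single ideal vertex, or $U\cap C=U\cap W_j$ has connected interior and lies in one spike.
Triangles in such boxes contribute nothing to $a_C(\til\Sigma)$.

The axis of $W_j$ ends in $\Omega$, while $\til\Sigma$ stays a bounded distance from $\C$. So only finitely
many triangles come within distance $1$ of the core. Let $z_j$ be their sum. The map $f_C$ takes each edge of
$\partial z_j$ into one closed edge of the tiling, where it is homotopic to its straightening rel endpoints.
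So $f_C(z_j)$ and its straightening have the same degree over each tile. It follows that
$a_C(\til\Sigma)=a_C(z_j)$ is $(q-2)\pi$ times the sum of these degrees.

To compute the degrees, choose $x$ in the interior of $P_0$. The preimages under $f$ of the two copies of
$p(x)$ are the rays $\ell^+=\{x\}\times(0,\infty)$ and $\ell^-=\{x\}\times(-\infty,0)$, which we orient away
from $\tau_j$. Near these rays, $f$ is the projection to $P$ followed by a homeomorphism. The normal disks to
$\ell^+$ and $\ell^-$ project to $P$ with opposite orientations, and the two halves of $S$ are mirror images.
So we can orient $S$ in such a way that $f$ preserves orientation on both normal disks.

The sum of the degrees, over all $C\subset W_j$ and all upper tiles, is then the algebraic intersection number
of $\til\Sigma$ with $\ell^+$. The same holds for the lower tiles and $\ell^-$. Both rays start in $N$ and
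converge to points of $\Omega$, and $\til\Sigma$ separates $N$ from $\Omega$. With $\til\Sigma$ co--oriented
towards $\Omega$, both intersection numbers are $1$. Therefore
$$\langle a,[\Sigma]\rangle=2(q-2)\pi k>8\pi|\chi(\Sigma)|,$$
which contradicts (\ref{upper}).
\end{pf}

\subsection{Asymptotic separation}

A lamination is {\em very full} if its complementary regions are ideal polygon bundles over $S^1$. If it is
also genuine, then it is essential and one of the polygons has at least three sides. We use the following
result from \cite{C06}.

\begin{thm}[Calegari]\label{promote}
Let $\F$ be a co--orientable taut foliation of $M$. Then either $\F$ has two--sided branching and is the weak
stable foliation of an Anosov flow, or there is a very full genuine lamination $\Lambda$ transverse to $\F$. In
the second case, each leaf of $\til\Lambda$ meets each leaf of $\til\F$ in at most one line.
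\end{thm}

\begin{rmk}
The alternative is Theorem A of \cite{C06}. The last sentence is not in the wording of that theorem, but
records how $\Lambda$ is constructed in \cite[\S5]{C06}. The universal circle has a monotone map
$\phi_\lambda$ onto the ideal boundary of each leaf $\lambda$ of $\til\F$, and carries an invariant family of
unlinked pairs of points. Such a pair $l$ determines at most one geodesic in each $\lambda$, the one with
endpoints $\phi_\lambda(l)$. As $\lambda$ varies these geodesics sweep out a surface. The leaves of
$\til\Lambda$ are obtained by splitting these surfaces apart, within the leaves of $\til\F$, where they run
together.
\end{rmk}

\begin{thm}\label{limitsets}
Let $\F$ be a taut foliation of a closed hyperbolic $3$--manifold. If $\F$ is not $\R$--covered, then no leaf of
$\til\F$ has limit set $S^2_\infty$. Moreover, $\F$ is asymptotically separated if and only if it has
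two--sided branching.
\end{thm}
\begin{pf}
The statement concerns only $\til\F$, so we may pass to a finite cover in which the manifold is oriented and $\F$
is co--oriented. Suppose $\F$ is not $\R$--covered, and let $\lambda$ be a leaf of $\til\F$.

Suppose first that $\F$ is the weak stable foliation of an Anosov flow. Fenley \cite{F22} proved that a
topological Anosov flow on a closed hyperbolic $3$--manifold which is not $\R$--covered is quasigeodesic, and the
constants can be taken uniform \cite{C06b}. So $\lambda$ is a union of uniform quasigeodesics with a common
endpoint, and is quasiconvex. If its limit set were $S^2_\infty$, it would come within a bounded distance of every
point. Then all its translates would meet a fixed ball, and by lemma~\ref{sides}(1) so would all sides. This
contradicts lemmas~\ref{sidesbushy} and \ref{pingpong}, with $H$ trivial.

Otherwise take $\Lambda$ as in theorem~\ref{promote}. A compact leaf of $\Lambda$ would be foliated by its
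intersection with $\F$, and so would be a $\pi_1$--injective torus or Klein bottle. Hence there is none. Let $W$ be
a lifted polygon region with $q\ge3$ sides. A cyclic group acts cocompactly on its core, so by
lemmas~\ref{sidesbushy} and \ref{pingpong} some side of a leaf of $\til\F$ misses the core. After translating
$\lambda$ into this side, we may assume that $\lambda$ misses the core.

The set $\lambda\cap W$ is connected or empty. For a path in $\lambda$ which leaves $W$ through a boundary leaf
$\Pi$ must return through $\Pi$, and the excursion can be replaced by a path in the line $\lambda\cap\Pi$. So
$\lambda\cap W$ lies in one spike, and $\lambda$ meets at most two boundary leaves of $W$. It therefore lies on one
side of a third. By theorem~\ref{polygon} it misses a hyperbolic half--space. This proves the first claim.

In particular some side of $\lambda$ contains a half--space. If $\F$ has two--sided branching, then by
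lemma~\ref{sides}(3) every side of every leaf contains one. Conversely, an asymptotically separated taut foliation
has two--sided branching by \cite[Theorems 2.2.10, 2.4.5 and 2.5.9]{C00}.
\end{pf}

If $\F$ is $\R$--covered, every leaf has limit set $S^2_\infty$ by a result of Fenley; see \cite[\S2.5]{C00}. So this
property characterizes $\R$--covered foliations. Theorem~\ref{limitsets} also verifies the hypothesis, that some
limit set is not $S^2_\infty$, under which Fenley \cite{F98} obtained the following conclusion.

\begin{cor}
Let $\F$ be a taut foliation of a closed hyperbolic $3$--manifold with two--sided branching. Then there is $d<2$ such
that the limit set of every leaf of $\til\F$ has Hausdorff dimension less than $d$.
\end{cor}

\section{The size of the gap}

\subsection{Perturbing a fibration}

It is shown in \cite{C00} that isotopic copies of one foliation with two--sided branching cannot converge to a
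fibration. If the isotopy class is allowed to vary, such convergence does occur.

\begin{thm}\label{nogap}
There is a closed hyperbolic $3$--manifold $M$ with a smooth family of taut foliations $\F_\epsilon$ such that $\F_0$ is
a fibration and $\F_\epsilon$ has two--sided branching for $\epsilon\ne0$. The differences
$\|([M],\F_\epsilon)\|_{FG}-\|[M]\|_G$ are positive for $\epsilon\neq 0$, and tend to $0$ with $\epsilon$.
\end{thm}
\begin{pf}
Let $\Psi\in SL(2,\Z)$ have an eigenvalue $\alpha>1$. Let $V_1,V_2$ be copies of $\Z^2$, put
$Q_i=V_i\rtimes_\Psi\langle t\rangle$, and let
$$Q=Q_1*_{\langle t\rangle}Q_2=(V_1*V_2)\rtimes\langle t\rangle.$$
The action of $t$ on $V_1*V_2$ lifts to an automorphism of the free group of rank $4$. This is induced by an
orientation--preserving homeomorphism $\phi$ of a handlebody of genus $4$. Twists about meridians act trivially on the
fundamental group of the handlebody, and two filling meridians give a group of such twists containing independent
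pseudo--Anosov maps of the boundary. Composing with a high power of a suitable one, we may assume $\phi$ is
pseudo--Anosov on the boundary. The mapping torus $M$ of this boundary map is hyperbolic. There is a surjection
$\theta:\Gamma\to Q$ whose composition with $Q\to\langle t\rangle$ is induced by the fibration.

Choose nonzero homomorphisms $u:V_1\to\R$ and $s:V_2\to\R$ with $u\circ\Psi=\alpha u$ and $s\circ\Psi=\alpha^{-1}s$. For
each $\epsilon$, the group $Q$ acts on $\mathbb{RP}^1$ by
$$t(x)=\alpha x,\qquad v(x)=x+\epsilon u(v),\qquad w(x)=\frac{x}{1-\epsilon s(w)x},$$
where $v\in V_1$ and $w\in V_2$. Lift the action of $Q_1$ to the universal cover $\R$ of $\mathbb{RP}^1$ so that it fixes
the preimages of $\infty$. Lift that of $Q_2$ so that it fixes the preimages of $0$. The two lifts of $t$ agree, since both
have fixed points. So we obtain actions $\rho_\epsilon$ of $Q$, and hence of $\Gamma$, on $\R$. Let $J\subset\R$ be a lift of
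the interval $(0,\infty)$. It is bounded, and is invariant under $\rho_\epsilon(t)$ for all $\epsilon$.

If $h:\til M\to\R$ lifts the fibration, then $d_0=\alpha^h:\til M\to J$ is a $\rho_0$--equivariant submersion. Equivariant
maps are sections of a bundle with fiber $\R$, so $d_0$ extends to a smooth family of $\rho_\epsilon$--equivariant maps
$d_\epsilon:\til M\to\R$. For small $\epsilon$ these are submersions, and their level sets define co--oriented foliations
$\F_\epsilon$ of $M$. They are taut, because they remain transverse to a volume preserving suspension flow.

Map $\til M$ equivariantly and piecewise linearly to the Bass--Serre tree of $Q$. Let $Z$ be the preimage of the midpoint of
the edge stabilized by $\langle t\rangle$. The image of a compact fundamental domain meets only finitely many midpoints of
edges, so $Z=\theta^{-1}(\langle t\rangle)Z_0$ for some compact $Z_0$. For small $\epsilon$ we have $d_\epsilon(Z_0)\subset J$,
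and therefore
$$d_\epsilon(Z)\subset J.$$

Fix such an $\epsilon\ne0$, and choose $v\in V_1$ and $w\in V_2$ with $\epsilon u(v)>0$ and $\epsilon s(w)>0$. Neither $v$ nor
$w$ moves any point of $\R$ to the left, and they have no common fixed point. So $vw$ and $wv$ move every point to the right.
Choose $g_1,g_2\in\Gamma$ mapping to $vw$ and $wv$, and a point $x\in Z$. For large $k$, the value of $d_\epsilon$ exceeds
$\sup J$ at both $g_1^kx$ and $g_2^kx$. The images of these points in the tree lie on opposite sides of the chosen midpoint, so
every path between them crosses $Z$. If their leaves had a common upper bound, there would be such a path along which
$d_\epsilon>\sup J$. So they have none.

It follows that $\F_\epsilon$ branches in the positive direction. For otherwise, having a common upper bound would be an
equivalence relation with open classes on the connected leaf space. The same argument with $v^{-1}$ and $w^{-1}$ gives
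branching in the negative direction.

By theorem~\ref{strict}, the difference of the norms is positive. The foliated norm is upper semi--continuous under convergence
of the tangent plane fields of taut foliations \cite[Theorem 3.1.2]{C00}, and it equals $\|[M]\|_G$ for the fibration $\F_0$. So
the difference tends to $0$.
\end{pf}

In particular, the foliated norm of $[M]$ can take infinitely many values on the taut foliations of one manifold, and branching
in at most one direction is not an open condition.

\begin{thebibliography}{99}

\bibitem{AS} S. Adams and R. Spatzier, {\it Kazhdan groups, cocycles and trees}, Amer. J. Math. {\bf 112} (1990).

\bibitem{Bo} F. Bonahon, {\it Bouts des vari\'et\'es hyperboliques de dimension $3$}, Ann. of Math. {\bf 124} (1986).

\bibitem{C00} D. Calegari, {\it The Gromov norm and foliations}, Geom. Funct. Anal. {\bf 10} (2000); arXiv:math/0007120.

\bibitem{C06} D. Calegari, {\it Promoting essential laminations}, Invent. Math. {\bf 166} (2006); arXiv:math/0210148.

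\bibitem{C06b} D. Calegari, {\it Universal circles for quasigeodesic flows}, Geom. Topol. {\bf 10} (2006).

\bibitem{CG} D. Calegari and D. Gabai, {\it Shrinkwrapping and the taming of hyperbolic $3$--manifolds}, J. Amer. Math. Soc. {\bf 19} (2006).

\bibitem{DM} B. Duchesne and N. Monod, {\it Group actions on dendrites and curves}, Ann. Inst. Fourier {\bf 68} (2018).

\bibitem{F98} S. Fenley, {\it Limit sets of foliations in hyperbolic $3$--manifolds}, Topology {\bf 37} (1998).

\bibitem{F22} S. Fenley, {\it Non $\R$--covered Anosov flows in hyperbolic $3$--manifolds are quasigeodesic}, arXiv:2210.09238.

\bibitem{FLT} S. Fenley, M. Landry and S. Taylor, {\it Simultaneous universal circles and continuous extension}, arXiv:2607.05703.

\bibitem{FGM} R. Frigerio, E. Grammatica and B. Martelli, {\it Efficient cycles of hyperbolic manifolds}, arXiv:2309.17198.

\bibitem{GO} D. Gabai and U. Oertel, {\it Essential laminations in $3$--manifolds}, Ann. of Math. {\bf 130} (1989).

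\bibitem{GL} D. Gaboriau and G. Levitt, {\it The rank of actions on $\R$--trees}, Ann. Sci. \'Ecole Norm. Sup. {\bf 28} (1995).

\bibitem{J} D. Jungreis, {\it Chains that realize the Gromov invariant of hyperbolic manifolds}, Ergodic Theory Dynam. Systems {\bf 17} (1997).

\bibitem{KM} J. Kahn and V. Markovic, {\it Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. {\bf 175} (2012).

\bibitem{K03} T. Kuessner, {\it Efficient fundamental cycles of cusped hyperbolic manifolds}, Pacific J. Math. {\bf 211} (2003); arXiv:math/0007003.

\bibitem{K} T. Kuessner, {\it Foliated norms on fundamental group and homology}, arXiv:math/0303234.

\bibitem{Me} G. Meigniez, {\it Bouts d'un groupe op\'erant sur la droite II}, T\^ohoku Math. J. {\bf 43} (1991).

\bibitem{S} M. Sageev, {\it Ends of group pairs and non--positively curved cube complexes}, Proc. London Math. Soc. {\bf 71} (1995).

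\bibitem{Z} R. Zimmer, {\it Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
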